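\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\title[Dynamical Localization under Finite Energy]{Dynamical Localization for Dependent Potentials under Finite Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Proofs of one-dimensional Anderson localization for singular potentials, such as Bernoulli potentials, rely on independence or on a structural substitute such as the Markov property. We show that a condition on the one-site conditional laws is enough. If a bounded random potential on $\Z$, or on a strip of any width, has conditional variance at least $\sigma^2>0$ at each site given all other sites, then exponential dynamical localization holds in expectation on the whole spectrum. No stationarity, mixing or regularity is assumed. We also show that dependence changes the size of the localization length drastically. For potentials with values $\pm\lambda$ and conditional probabilities in $[1/4,3/4]$, the worst-case localization length lies between $\exp(\lambda^{-1/2+o(1)})$ and $\exp(\lambda^{-2+o(1)})$ as $\lambda\to0$, whereas the classical scale for independent disorder is $\lambda^{-2}$. As an application, we prove disorder-free localization in the Falicov--Kimball chain, with or without long-range interactions, at every positive temperature and every nonzero coupling.
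\end{abstract}

\maketitle

\section{Introduction}

Arbitrarily weak independent disorder stops a quantum particle in one dimension. In many physical systems, however, the disorder is not independent. The atoms of an alloy interact before they freeze, so their arrangement is a sample from a Gibbs measure. In models with heavy and light particles, the light particles themselves induce an interaction of unbounded range between the heavy ones. The resulting potential takes only a few values, need not be mixing, and has a joint law that is hard to analyze. Usually the only tractable object is the conditional law of one site given all the others.

We study this situation for the block Jacobi operator
\begin{equation}\label{model}
(H\psi)_n=B_n\psi_{n+1}+B_{n-1}^\top\psi_{n-1}+V_n\psi_n,\qquad \psi\in\ell^2(\Z;\mathbb C^W).
\end{equation}
Here $B_n$ and $V_n$ are random real $W\times W$ matrices, $V_n$ is symmetric, and $\|B_n\|$, $\|B_n^{-1}\|$, $\|V_n\|\le K$ for a constant $K\ge1$. We call $\omega_n=(B_n,V_n)$ the $n$-th \emph{layer}, and the diagonal entries $v_{n,i}=V_n(i,i)$ the \emph{potential}. The model includes Schr\"odinger operators on $\Z$ (where $W=1$ and $B_n=1$) and on strips. With $P_x$ denoting the projection on layer $x$, the \emph{eigenfunction correlator} is
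\[
Q(x,y):=\sup\big\{\|P_xf(H)P_y\|:\ f\text{ Borel},\ |f|\le1\big\}.
\]
It dominates $\sup_t\|P_xe^{-itH}P_y\|$. Exponential decay of $\E Q(x,y)$ in $|x-y|$ is called \emph{exponential dynamical localization in expectation}; see \cite{AW}.

For i.i.d.\ potentials with singular laws, localization was proved by Carmona, Klein and Martinelli \cite{CKM} on $\Z$, and by Klein, Lacroix and Speis \cite{KLS} on strips. Shorter proofs and stronger dynamical statements appear in \cite{BDF,JZ,GZ,MS}. Gorodetski and Kleptsyn \cite{GK} removed the assumption of identical distribution on $\Z$. They proved spectral and dynamical localization for bounded \emph{independent} potentials with variances bounded below; see also \cite{Zieber}.

For dependent potentials, there are two lines of work. The first assumes that the conditional laws are regular \cite{SW,vDK,AM}, which excludes atoms. The second allows atoms, but needs a specific form of dependence. It covers measures with bounded distortion on subshifts of finite type \cite{ADZ1,ADZ2}, block factors of i.i.d.\ sequences \cite{DGK}, and Markov and hidden Markov potentials \cite{HMM}; see \cite{Gold} for non-stationary Markov products of matrices. Some assumption on the dependence is needed, since even the random dimer model has delocalized dynamics \cite{JSS}. Accordingly, dynamical localization in \cite{ADZ2,DGK} holds away from exceptional energies.

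This leaves open whether localization follows merely from the non-degeneracy of each site given the rest. In percolation theory, a condition of this kind is called \emph{finite energy} \cite{NS}. In this paper, we show that it does follow, with no exceptional energies.

\subsection{Our Contributions}
We prove exponential dynamical localization in expectation for \eqref{model} when the one-site conditional variances of the potential are bounded below (Section \ref{sec:loc}). The constants depend only on this bound, on $K$ and on $W$. This removes independence from the localization theorem of \cite{GK}, and extends it to strips. To our knowledge, no earlier result gives dynamical localization for singular potentials from one-site conditional laws alone. The main step is a Furstenberg-type theorem with exponential error probability (Section \ref{sec:growth}).

We then show that at weak disorder the worst-case localization length is exponential in a power of the inverse coupling (Section \ref{sec:weak}). Finally, we apply the results to the Falicov--Kimball chain (Section \ref{sec:FK}), and close with some open questions.

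\section{Main Results and Their Proofs}

In this section, we state our three theorems and then prove them. The proofs of the supporting lemmas are given in the appendix.

\subsection{Localization under finite energy}\label{sec:loc}
Let $\cA$ be the compact set of admissible values of a layer, and let $\omega^{n,i}$ denote all matrix entries of $\omega=(\omega_k)$ other than $v_{n,i}$.

\begin{assumption}\label{FE}
There is $\sigma>0$ such that $\Var(v_{n,i}\mid\omega^{n,i})\ge\sigma^2$ almost surely, for all $n$ and $i$.
\end{assumption}

The assumption also makes sense for finitely many layers. If $\omega$ satisfies it, then so does the conditional law of any finite set of layers given the others, almost surely.

\begin{thm}\label{main}
Under Assumption \ref{FE}, there is a finite $\xi=\xi(K,W,\sigma)$ such that
\begin{equation}\label{EDL}
\E Q(x,y)\le 2e^{-|x-y|/\xi}\qquad\text{for all }x,y\in\Z.
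\end{equation}
Moreover, almost surely $H$ has pure point spectrum, and each eigenfunction satisfies $|\psi_y|=O(e^{-|y|/(2\xi)})$.
\end{thm}

The proof is in Section \ref{sec:pfmain}. We first illustrate the scope of the assumption.

\begin{example}[Independent potentials]
Assumption \ref{FE} holds if the $v_{n,i}$ are independent with variances at least $\sigma^2$ and the other entries are deterministic. The background need not be periodic, and no irreducibility condition is needed.
\end{example}

\begin{example}[Ising potentials]
Let $V_n=\lambda s_n$ with $\lambda\neq0$, where $s\in\{-1,1\}^\Z$ is sampled from any Ising Gibbs measure with couplings satisfying $\sup_n\sum_k|J_{nk}|<\infty$. At inverse temperature $\beta$, the conditional variance is $\lambda^2\cosh^{-2}(\beta\sum_kJ_{nk}s_k)$. So Theorem \ref{main} applies for every $\beta<\infty$. This includes the Dyson models $J_{nk}=|n-k|^{-\alpha}$, $1<\alpha\le2$, at and below their critical temperatures.
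\end{example}

\begin{example}[One-sided conditioning is not enough]
Let the $\varphi_n$ be i.i.d.\ uniform on $\{1,2\}$, and consider the Schr\"odinger operator on $\Z$ with $V_n=-(\varphi_{n+1}+\varphi_{n-1})/\varphi_n$. The variance of $V_n$ given its past is at least $1/16$, and so is its variance given its future. We have $H\varphi=0$ and
\[
\langle\psi,H\psi\rangle=-\sum_n\varphi_n\varphi_{n+1}\,|\psi_{n+1}/\varphi_{n+1}-\psi_n/\varphi_n|^2,
\]
so $H\le0$ and $H$ has trivial kernel in $\ell^2$. Hence $|e^{tH}(0,y)|\le Q(0,y)$ for $t\ge0$, and $e^{tH}(0,y)\to0$ as $t\to\infty$. But $\varphi_0=\sum_ye^{tH}(0,y)\varphi_y$ for all $t$. By dominated convergence, $\sum_yQ(0,y)=\infty$ for every realization.
\end{example}

\subsection{Growth of transfer matrices}\label{sec:growth}
The spectrum of $H$ lies in $I=[-3K,3K]$. For a real solution of $H\psi=E\psi$, not necessarily in $\ell^2$, set $\Psi_n=(\psi_n,B_{n-1}^\top\psi_{n-1})\in\R^{2W}$. Then
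\[
\Psi_{n+1}=A_n\Psi_n,\qquad A_n=A_n(E)=\begin{pmatrix}B_n^{-1}(E-V_n)&-B_n^{-1}\\ B_n^\top&0\end{pmatrix}.
\]
For any $x,y\in\Z$, let $T_{x,y}=T_{x,y}(E)$ be the matrix that takes $\Psi_x$ to $\Psi_y$. These matrices preserve the symplectic form $\Omega((a,b),(a',b'))=a\cdot b'-b\cdot a'$. Both $A_n$ and $A_n^{-1}$ are affine in $E$. We fix $\Lambda=\Lambda(K)\ge e$ that bounds their norms, and the norms of their $E$-derivatives, on $I$.

A subspace $F\subset\R^{2W}$ is \emph{Lagrangian} if $\dim F=W$ and $\Omega$ vanishes on $F$. We write
\[
s(T,F):=\min\{|Tu|:u\in F,\ |u|=1\}.
\]

\begin{thm}\label{LDT}
Under Assumption \ref{FE}, there is $\gamma=\gamma(K,W,\sigma)>0$ such that for all $p\in\Z$ and $n\ge1$,
\[
\p\Big(s(T_{p,p+n}(E),F)\le e^{\gamma n}\ \Big|\ \omega_k,\ k\notin[p,p+n)\Big)\le5e^{-\gamma n}.
\]
Here the energy $E\in I$ and the Lagrangian subspace $F$ may be any measurable functions of the conditioned layers.
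\end{thm}

\subsection{The localization length at weak disorder}\label{sec:weak}
Let $W=1$ and $B_n=1$. Let $\mathcal P_\lambda$ be the class of laws of potentials $V\in\{-\lambda,\lambda\}^\Z$ with
\begin{equation}\label{quarter}
\tfrac14\le\p(V_n=\lambda\mid V_k,\ k\ne n)\le\tfrac34\qquad\text{for all }n.
\end{equation}
Let $\xi(\lambda)$ be the least $\xi$ for which \eqref{EDL} holds throughout $\mathcal P_\lambda$.

\begin{thm}\label{weak}
There are absolute constants $c,C>0$ such that for all small $\lambda>0$,
\[
\exp\Big(\frac{c\,\lambda^{-1/2}}{\log(1/\lambda)}\Big)\le\xi(\lambda)\le\exp\big(C\lambda^{-2}\log(1/\lambda)\big).
\]
\end{thm}

For i.i.d.\ potentials, the Lyapunov exponent inside the band is of order $\lambda^2$ \cite{PF}. It is known that correlations can cancel this leading term \cite{IK}. Theorem \ref{weak} shows that they can push the localization length beyond every power of $1/\lambda$, even though each site stays uniformly unpredictable from all the others.

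\subsection{Proof of Theorem \ref{LDT}}
In order to reuse the argument for Theorem \ref{weak}, we express all constants through a single length.

\begin{defi}
The law of $\omega$ has \emph{growth scale} $m$ if, for every $p$, the conditional law of $(\omega_p,\dots,\omega_{p+m-1})$ given the other layers almost surely satisfies
\begin{equation}\label{block}
\E\log s(T_{p,p+m}(E),F)\ge1\quad\text{for all $E\in I$ and all Lagrangian $F$}.
\end{equation}
\end{defi}

The proof has two steps:
\begin{itemize}
\item \textbf{Step 1:} Show that Assumption \ref{FE} gives a growth scale $m=m(K,W,\sigma)$.
\item \textbf{Step 2:} Deduce the large deviation bound from \eqref{block}.
\end{itemize}

Step 1 is a compactness argument in the spirit of Furstenberg and Kifer \cite{FK}, and it leads to a stationary sequence. For any $\omega$ and fixed $E$, let $\cS=\cS(\omega)$ be the space of vectors $u$ for which $T_{0,n}u$ decays exponentially as $n\to+\infty$. Define $\cU$ in the same way for $n\to-\infty$. If $\omega$ is stationary, the Oseledets theorem \cite{Arnold} gives almost surely an equivariant splitting
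\begin{equation}\label{osel}
\R^{2W}=\cU\oplus\cC\oplus\cS,
\end{equation}
where nonzero vectors of $\cC$ have exponent zero in both time directions. Vectors outside $\cC\oplus\cS$ have a positive growth rate as $n\to+\infty$, and vectors outside $\cU\oplus\cC$ have a positive growth rate as $n\to-\infty$. Ergodicity is not required. The next two lemmas are proved in Appendix \ref{app:A}.

\begin{lem}\label{nozero}
If $\omega$ is stationary and satisfies Assumption \ref{FE}, then $\cC=\{0\}$ almost surely.
\end{lem}

\begin{lem}\label{trans}
Let $F_0$ be a random Lagrangian subspace with $\Var(v_{n,i}\mid\omega^{n,i},F_0)\ge\sigma^2$ for all $n\ge0$ and all $i$. Then $F_0\cap\cS=\{0\}$ almost surely.
\end{lem}

\emph{Step 1.} It suffices to find $m$ such that \eqref{block} holds for every law on $\cA^m$ satisfying Assumption \ref{FE}. Suppose that there is none. Then for each $m$ there are such a law, an energy $E_m$ and a Lagrangian subspace $F^m$ with $\E\log s(T_{0,m}(E_m),F^m)<1$. Choose measurably a line $u\subset F^m$ on which the minimum defining $s$ is attained. Set
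\[
F_n=T_{0,n}F^m,\qquad u_n=T_{0,n}u\qquad(0\le n<m).
\]
Extend $(\omega_n,F_n,u_n)$ periodically to $n\in\Z$, and shift it by an independent uniform element of $\{0,\dots,m-1\}$. This gives a stationary process with a compact state space.

Along a subsequence, $E_m\to E$ and these processes converge weakly to a stationary process, which we again denote by $(\omega_n,F_n,u_n)$. In the limit, almost surely
\[
F_{n+1}=A_n(E)F_n,\qquad u_{n+1}=A_n(E)u_n,\qquad u_n\subset F_n,
\]
because before the limit each relation fails with probability at most $1/m$. Represent $u_0$ by a unit vector. Before the limit, $\E\log|A_0u_0|$ equals $m^{-1}\E\log s(T_{0,m},F^m)$. So in the limit,
\begin{equation}\label{nonpos}
\tfrac1n\E\log|T_{0,n}u_0|=\E\log|A_0u_0|\le0\qquad\text{for all }n\ge1.
\end{equation}

Next, fix $n\ge0$ and $i$. Let $f\ge0$ and $g$ be continuous functions of $F_0$ and of finitely many entries of $\omega^{n,i}$. For all but $O(1)$ values of the shift, the indices involved lie in one period, and $F_0$ is a function of the layers of that period which precede layer $0$. Hence
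\[
\E\big[f\cdot\big((v_{n,i}-g)^2-\sigma^2\big)\big]\ge-O(1/m)
\]
before the limit, and this expectation is nonnegative in the limit. By approximation, it is nonnegative for all bounded measurable $f\ge0$ and $g$ of $(\omega^{n,i},F_0)$. This is the hypothesis of Lemma \ref{trans}. By the law of total variance and stationarity, $\omega$ also satisfies Assumption \ref{FE}.

Lemmas \ref{nozero} and \ref{trans} now show that $u_0\notin\cC\oplus\cS$ almost surely. Thus $n^{-1}\log|T_{0,n}u_0|$ has a strictly positive limit. By bounded convergence, this contradicts \eqref{nonpos}.

\emph{Step 2.} Suppose that the law has growth scale $m$, and set
\begin{equation}\label{gamma}
\tau=(m\log\Lambda)^{-2},\qquad\gamma=\tau/(4m).
\end{equation}
All probabilities are now conditional on the layers outside $[p,p+n)$. Let $q=\lfloor n/m\rfloor$, and for $0\le j<q$ define
\[
X_j=\log s(T_{p+jm,\,p+(j+1)m},\,T_{p,p+jm}F).
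\]
Since $s(T'T,F)\ge s(T',TF)\,s(T,F)$, we have $\log s(T_{p,p+n},F)\ge\sum_jX_j-m\log\Lambda$. Also $|X_j|\le m\log\Lambda$, and by \eqref{block} the mean of $X_j$ given the earlier blocks is at least $1$. By Hoeffding's lemma, the conditional mean of $e^{-\tau X_j}$ is at most $e^{-\tau/2}$. Therefore
\[
\p\Big(\log s(T_{p,p+n},F)\le\frac n{4m}\Big)\le\exp\Big(\frac{\tau n}{4m}+\tau m\log\Lambda-\frac{\tau q}2\Big)\le e^{3/2}e^{-\gamma n}.
\]
As $\gamma\le1/(4m)$, Theorem \ref{LDT} follows.\qed

\subsection{Proof of Theorem \ref{main}}\label{sec:pfmain}
We prove the more precise statement that
\begin{equation}\label{poly}
\text{growth scale $m$ implies \eqref{EDL} with }\xi\le C(K,W)\,m^{13}.
\end{equation}
In this proof, $C$ denotes constants depending only on $K$ and $W$. With $\gamma$ as in \eqref{gamma}, put $a=\gamma^2/(8\log\Lambda)$ and $k(\ell)=\lfloor\gamma\ell/(2\log\Lambda)\rfloor\le\ell$. Define
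\[
\rho_{x,\ell}(E)=\min_{|u|=1}\big(|T_{x,x-\ell}(E)u|^2+|T_{x,x+k(\ell)}(E)u|^2\big)^{1/2}.
\]
When $\rho_{x,\ell}(E)$ is large, every solution grows in at least one direction away from $x$. The following lemma, proved in Appendix \ref{app:B}, takes the place of a Wegner estimate.

\begin{lem}\label{regular}
Given the layers outside $[x-\ell,x+\ell)$, and for any $E\in I$ determined by them, the probability that $\rho_{x,\ell}(E)\le e^{a\ell}$ is at most $10e^{-a\ell}$.
\end{lem}

We pass from one energy to all energies by counting zeros of a polynomial, a device familiar from the independent case (see, e.g., \cite{JZ}). Let $n=y-x>0$, $L=\lfloor n/2\rfloor$ and $\ell=\lfloor aL/(4\log\Lambda)\rfloor$. The intervals $[x-\ell,x+\ell)$ and $[y-L,y+L)$ are disjoint. We claim that
\begin{equation}\label{claim}
\E Q(x,y)\le Cne^{-a\ell}.
\end{equation}
Since $Q\le1$, we may assume that $a\ell\ge1$.

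Let $Z=\{E\in I:\rho_{y,L}(E)\le e^{aL}\}$. By Lemma \ref{regular}, Fubini's theorem and Markov's inequality, $Z$ has Lebesgue measure at most $e^{-aL/2}$, except with probability $60Ke^{-aL/2}$. Suppose that this bound on the measure holds. The number $\rho_{y,L}(E)^2$ is the least eigenvalue of a symmetric $2W\times2W$ matrix $G(E)$ whose entries are polynomials of degree at most $2L$. The polynomial $\det(G(E)-e^{2aL})$ is nonzero on $I\setminus Z$, and vanishes at the boundary points of $Z$ inside $I$. So $Z$ is a union of at most $4WL+1$ closed intervals, each of length at most $e^{-aL/2}$.

These intervals are determined by the layers in $[y-L,y+L)$, so Lemma \ref{regular} applies at their left endpoints. Except with probability $10(4WL+1)e^{-a\ell}$, we have $\rho_{x,\ell}>e^{a\ell}$ at all these endpoints. The function $\rho_{x,\ell}$ is Lipschitz on $I$ with constant $2\ell\Lambda^\ell\le\Lambda^{2\ell}\le e^{aL/2}$. Hence $\rho_{x,\ell}\ge e^{a\ell}-1$ on $Z$. Altogether, with probability at least $1-Cne^{-a\ell}$,
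\begin{equation}\label{either}
\max\{\rho_{x,\ell}(E),\rho_{y,L}(E)\}\ge\tfrac12e^{a\ell}\qquad\text{for all }E\in I.
\end{equation}

Assume \eqref{either}. Let $H^N$ be the restriction of $H$ to the layers in $[-N,N]$, with $N$ large. Let $(\psi^j)$ be a real orthonormal eigenbasis of $H^N$, with eigenvalues $E_j\in I$. For each interior layer $z$, we have $\sum_j|\Psi^j_z|^2\le M:=W(1+K^2)$. By the definition of $\rho$,
\[
\sum_{j:\ \rho_{x,\ell}(E_j)\ge e^{a\ell}/2}|\Psi^j_x|^2\le4e^{-2a\ell}\sum_j\big(|\Psi^j_{x-\ell}|^2+|\Psi^j_{x+k(\ell)}|^2\big)\le8Me^{-2a\ell}.
\]
By \eqref{either}, the remaining indices satisfy the same bound at $y$. The Cauchy--Schwarz inequality gives, for $|f|\le1$,
\[
\|P_xf(H^N)P_y\|\le\sum_j|\Psi^j_x||\Psi^j_y|\le6Me^{-a\ell}.
\]
For continuous $f$, the operators $f(H^N)$ converge strongly to $f(H)$. By Lusin's theorem, continuous $f$ suffice in the definition of $Q$. This proves \eqref{claim}.

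Now $a\ell\ge n/\xi_0-2$, where $\xi_0=8a^{-2}\log\Lambda\le Cm^{12}$. So $\E Q(x,y)\le\min\{1,De^{-n/(2\xi_0)}\}$ with $D=C\xi_0\ge2$. Raising the right side to the power $1/\log_2D$ gives \eqref{EDL} with $\xi=2\xi_0\log_2D$. This proves \eqref{poly}.

Finally, \eqref{EDL} implies that almost surely $\sum_ye^{|y|/(2\xi)}Q(x,y)<\infty$ for every $x$. The RAGE theorem \cite{AW} then shows that $H$ has pure point spectrum. Let $\Pi_E$ be the projection on an eigenspace. A solution that vanishes on layers $0$ and $1$ is zero, so the eigenspace is spanned by the ranges of $\Pi_EP_0$ and $\Pi_EP_1$. Since $\|P_y\Pi_EP_x\|\le Q(x,y)$, the stated decay follows.\qed

\subsection{Proof of Theorem \ref{weak}}
Here $K=W=1$ and $\lambda\le1/2$, and $c,C$ denote absolute constants. The transfer matrices lie in $SL_2(\R)$, so $\|T^{-1}\|=\|T\|\ge1$. Under \eqref{quarter}, any prescribed word on $k$ sites has conditional probability at least $4^{-k}$, given all other sites.

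\emph{Upper bound.} We make Step 1 above quantitative. The main point is that a fixed vector does not fall far behind the norm. The proof is in Appendix \ref{app:C}.

\begin{lem}\label{depth}
Let $(V_0,\dots,V_{n-1})$ satisfy \eqref{quarter}, let $E\in I$, and let $|u|=1$. Then
\[
\E\max_{0\le x\le n}\log\frac{\|T_{0,x}\|}{|T_{0,x}u|}\le D:=C\log(1/\lambda).
\]
\end{lem}

Put $b=4D+2$. By Lemma \ref{word} in Appendix \ref{app:E}, there is $k\le C\lambda^{-2}\log(1/\lambda)$ such that for each $E\in I$, some word of length $k$ has a transfer matrix of norm at least $e^{2b}$. Let $m=k4^k$, and let $(V_0,\dots,V_{m-1})$ satisfy \eqref{quarter}. With probability at least $1-1/e$, this word occupies one of the $4^k$ consecutive blocks of length $k$. In that case, $\|T_{0,x}\|\ge e^b$ at one of the two ends of that block.

Let $\chi$ be the first $x$ with $\|T_{0,x}\|\ge e^b$, or $\chi=m$ if there is none. Lemma \ref{depth} gives $\E\log|T_{0,\chi}u|\ge b/2-D$. Given $\chi$ and the sites before it, the remaining sites still satisfy \eqref{quarter}. A second application of Lemma \ref{depth} gives
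\[
\E\log|T_{0,m}u|\ge b/2-2D=1.
\]
So every law in $\mathcal P_\lambda$ has growth scale $m$, and \eqref{poly} gives the upper bound.

\emph{Lower bound.} The following lemma, proved in Appendix \ref{app:D}, provides a long block that is transparent at energy zero.

\begin{lem}\label{transparent}
Let $\lambda$ be small, $J=\lfloor\lambda^{-1/2}/\log(1/\lambda)\rfloor$ and $n=2^J-1$. There is a law of $(V_1,\dots,V_n)\in\{-\lambda,\lambda\}^n$ satisfying \eqref{quarter} such that, with probability at least $1/2$,
\begin{equation}\label{flat}
\|T_{1,x}(0)\|\le3\qquad\text{for all }1\le x\le n+1.
\end{equation}
\end{lem}

Use independent fair signs on the other sites, and suppose that \eqref{flat} holds. Let $\psi$ solve $H\psi=0$ with $|\Psi_1|=1$, so that $1/3\le|\Psi_x|\le3$ for $1\le x\le n+1$. Put $\phi_x=g_x\psi_x$, where $g_x=n^{-1}\max\{0,\min(x,n+1-x)\}$. Then
\[
(H\phi)_x=(g_{x+1}-g_x)\psi_{x+1}+(g_{x-1}-g_x)\psi_{x-1}.
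\]
Thus $\|H\phi\|^2\le C/n$, while $\|\phi\|^2\ge cn$. So at least half of the spectral mass of $\phi$ lies in $[-C_1/n,C_1/n]$, for an absolute constant $C_1$.

By Theorem \ref{main}, $H$ has an orthonormal eigenbasis $(\psi^j)$, with eigenvalues $E_j$. Since $\phi$ is supported in $[1,n]$, we obtain
\[
\sum_{j:\,|E_j|\le C_1/n}\ \sum_{x=1}^n|\psi^j_x|^2\ge\frac12 .
\]
For $1\le x\le n+1$, the matrix $T_{1,x}(0)^{-1}T_{1,x}(E)$ is a product of at most $n$ factors, each within $9|E|$ of the identity. So $\|T_{1,x}(E_j)\|\le C$ for the indices above, and $|\psi^j_x|^2\le C|\Psi^j_1||\Psi^j_{n+1}|$. The eigenvalues are simple because $W=1$, so $Q(x,y)=\sum_j|\psi^j_x\psi^j_y|$. It follows that
\[
\frac cn\le\sum_{x\in\{0,1\}}\ \sum_{y\in\{n,n+1\}}\E Q(x,y)\le8e^{-(n-1)/\xi(\lambda)}.
\]
Hence $\xi(\lambda)\ge cn/\log n$, which gives the lower bound.\qed

\section{Application to the Falicov--Kimball Chain}\label{sec:FK}

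The Falicov--Kimball model couples itinerant fermions $c_x$ to static classical variables $s_x\in\{-1,1\}$. On $[-N,N]$, its Hamiltonian is
\[
\mathcal H(s)=\sum_x(c_x^*c_{x+1}+c_{x+1}^*c_x)+\sum_x(Us_x-\mu)c_x^*c_x-\sum_{x<y}J_{xy}s_xs_y-h\sum_xs_x,
\]
where $J$ is symmetric and $J_*:=\sup_x\sum_y|J_{xy}|<\infty$. There is no quenched disorder. At inverse temperature $\beta$, the configuration $s$ has probability proportional to $\operatorname{Tr}e^{-\beta\mathcal H(s)}$. Given $s$, the fermions evolve under \eqref{model} with $W=1$, $B_n=1$ and $V_n=Us_n$.

Localization by this thermal potential is known as \emph{disorder-free localization}. It was studied numerically in \cite{AJRK} in two dimensions, and in \cite{HWK} for a chain with long-range couplings that orders at low temperature. By an \emph{equilibrium law}, we mean any weak limit point of the laws of $s$ as $N\to\infty$.

\begin{cor}
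Let $U\ne0$ and $\beta<\infty$. Then \eqref{EDL} holds under every equilibrium law. In particular, the expected absolute value of the net number of fermions that cross a given bond up to time $t$ is bounded uniformly in $t$.
\end{cor}

\begin{proof}
Flipping one $s_x$ changes $\mathcal H(s)$ by an operator of norm at most $M=2(|U|+J_*+|h|)$. By the min-max principle, it changes $\operatorname{Tr}e^{-\beta\mathcal H(s)}$ by a factor at most $e^{\beta M}$. Thus $\p(\{s_x=\pm1\}\cap D)\ge\p(D)/(1+e^{\beta M})$ for every cylinder event $D$ not involving $x$. These inequalities pass to weak limits. So Assumption \ref{FE} holds, and Theorem \ref{main} applies.

Let $\Pi=\sum_{x\le0}P_x$. The net number of fermions that cross the bond $(0,1)$ is the second quantization of $e^{itH}\Pi e^{-itH}-\Pi$. Its norm is at most the trace norm of $[\Pi,e^{-itH}]$, which is at most $2\sum_{x\le0<y}Q(x,y)$. By \eqref{EDL}, this sum has finite expectation.
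\end{proof}

The same proof works on a strip of any width.

\section{Discussions}

We have shown that a lower bound on the one-site conditional variances implies exponential dynamical localization in quasi-one-dimensional systems, whatever the joint law may be. The joint law does affect the localization length, which can be much larger than in the independent case.

Three questions remain open. First, Theorem \ref{weak} places $\log\log\xi(\lambda)/\log(1/\lambda)$ asymptotically between $1/2$ and $2$, and we do not know its limit. Second, our bound on $\xi$ is explicit only in the setting of Theorem \ref{weak}. By \eqref{poly}, an explicit growth scale would give an explicit bound on strips as well. Third, we have assumed that the potential is bounded, and it is natural to ask whether a conditional moment bound would suffice.

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.}, 157, 1993.
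\bibitem{AW} M. Aizenman and S. Warzel. \emph{Random Operators}. American Mathematical Society, 2015.
\bibitem{AJRK} A. Antipov, Y. Javanmard, P. Ribeiro and S. Kirchner. Interaction-tuned Anderson versus Mott localization. \emph{Phys. Rev. Lett.}, 117, 2016.
\bibitem{Arnold} L. Arnold. \emph{Random Dynamical Systems}. Springer, 1998.
\bibitem{ADZ1} A. Avila, D. Damanik and Z. Zhang. Schr\"odinger operators with potentials generated by hyperbolic transformations: I. Positivity of the Lyapunov exponent. \emph{Invent. Math.}, 231, 2023.
\bibitem{ADZ2} A. Avila, D. Damanik and Z. Zhang. Schr\"odinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization. arXiv:2402.00215, 2024.
\bibitem{BDF} V. Bucaj, D. Damanik, J. Fillman, V. Gerbuz, T. VandenBoom, F. Wang and Z. Zhang. Localization for the one-dimensional Anderson model via positivity and large deviations for the Lyapunov exponent. \emph{Trans. Amer. Math. Soc.}, 372, 2019.
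\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli. Anderson localization for Bernoulli and other singular potentials. \emph{Comm. Math. Phys.}, 108, 1987.
\bibitem{Chat} S. Chatterjee. Estimation in spin glasses: a first step. \emph{Ann. Statist.}, 35, 2007.
\bibitem{DGK} D. Damanik, A. Gorodetski and V. Kleptsyn. Localization for random Schr\"odinger operators defined by block factors. arXiv:2504.08153, 2025.
\bibitem{vDK} H. von Dreifus and A. Klein. Localization for random Schr\"odinger operators with correlated potentials. \emph{Comm. Math. Phys.}, 140, 1991.
\bibitem{FK} H. Furstenberg and Y. Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.}, 46, 1983.
\bibitem{GZ} L. Ge and X. Zhao. Exponential dynamical localization in expectation for the one dimensional Anderson model. \emph{J. Spectr. Theory}, 10, 2020.
\bibitem{Gold} I. Goldsheid. Exponential growth of products of non-stationary Markov-dependent matrices. \emph{Int. Math. Res. Not.}, 2022.
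\bibitem{GK} A. Gorodetski and V. Kleptsyn. Non-stationary Anderson localization. \emph{Comm. Amer. Math. Soc.}, 5, 2025.
\bibitem{HWK} T. Hodson, J. Willsher and J. Knolle. One-dimensional long-range Falicov--Kimball model: thermal phase transition and disorder-free localization. \emph{Phys. Rev. B}, 104, 2021.
\bibitem{IK} F. Izrailev and A. Krokhin. Localization and the mobility edge in one-dimensional potentials with correlated disorder. \emph{Phys. Rev. Lett.}, 82, 1999.
\bibitem{JSS} S. Jitomirskaya, H. Schulz-Baldes and G. Stolz. Delocalization in random polymer models. \emph{Comm. Math. Phys.}, 233, 2003.
\bibitem{JZ} S. Jitomirskaya and X. Zhu. Large deviations of the Lyapunov exponent and localization for the 1D Anderson model. \emph{Comm. Math. Phys.}, 370, 2019.
\bibitem{KLS} A. Klein, J. Lacroix and A. Speis. Localization for the Anderson model on a strip with singular potentials. \emph{J. Funct. Anal.}, 94, 1990.
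\bibitem{Led} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186. Springer, 1986.
\bibitem{MS} D. Macera and S. Sodin. Anderson localisation for quasi-one-dimensional random operators. \emph{Ann. Henri Poincar\'e}, 23, 2022.
\bibitem{NS} C. Newman and L. Schulman. Infinite clusters in percolation models. \emph{J. Stat. Phys.}, 26, 1981.
\bibitem{PF} L. Pastur and A. Figotin. \emph{Spectra of Random and Almost-Periodic Operators}. Springer, 1992.
\bibitem{SW} B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.}, 39, 1986.
\bibitem{HMM} Spectral theory of one-dimensional Schr\"odinger operators with Markov, hidden Markov, and unbounded i.i.d.\ potentials. arXiv:2612.35773, 2026.
\bibitem{Viana} M. Viana. \emph{Lectures on Lyapunov Exponents}. Cambridge University Press, 2014.
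\bibitem{Zieber} K. Zieber. Localization of the one-dimensional non-stationary Anderson model. \emph{J. Math. Phys.}, 67, 2026.
\end{thebibliography}

\appendix

\section{Proofs of Lemmas \ref{nozero} and \ref{trans}}\label{app:A}

Both proofs use the exchangeable pair obtained by resampling one site, as in Chatterjee's analysis of the pseudolikelihood \cite{Chat}. Let $\mathcal G$ be the $\sigma$-field generated by $\omega^{n,i}$, together with $F_0$ in the case of Lemma \ref{trans}. Form $\omega'$ by replacing $v_{n,i}$ with a conditionally independent copy $v_{n,i}+t$, given $\mathcal G$. Then $\omega'$ has the same law as $\omega$, jointly with $F_0$. Since $\E[t^2\mid\mathcal G,v_{n,i}]\ge\sigma^2$ and $|t|\le2K$,
\begin{equation}\label{move}
\p(t\ne0\mid\mathcal G,v_{n,i})\ge\delta:=\sigma^2/(4K^2).
\end{equation}
Let $f=(0,e_i)\in\R^{2W}$ and $\pi(z)=\Omega(z,f)$, so that $\pi(\Psi_n)=\psi_n(i)$. The only transfer matrix that changes is $A_n$, which becomes
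\begin{equation}\label{shear}
A_n'z=A_n\big(z+t\pi(z)f\big).
\end{equation}

\subsection*{Proof of Lemma \ref{nozero}}
We use Ledrappier's invariance principle \cite{Led}; see also \cite[Chapter 7]{Viana}.

\begin{quote}
Let $\theta$ be a measure-preserving map of a standard probability space $(X,\p)$, not necessarily invertible. Let $A:X\to GL_r(\R)$ be measurable, with $\|A^{\pm1}\|$ bounded. Suppose that the largest and smallest Lyapunov exponents agree almost everywhere. Let $\nu$ be a probability measure on $X\times\R P^{r-1}$ with marginal $\p$, invariant under $(x,u)\mapsto(\theta x,A(x)u)$. Then its disintegration satisfies $A(x)\nu_x=\nu_{\theta x}$ almost everywhere.
\end{quote}

Let $\theta$ be the shift. Suppose that $\dim\cC=r\ge1$ with positive probability. This event is shift invariant. It is determined by $\omega_{\ge0}$, and also by $\omega_{<0}$. We work on this event. Because $\Omega$ is conserved, $\cC$ is $\Omega$-orthogonal to $\cS$ and to $\cU$. Hence $\Omega$ is non-degenerate on $\cC$. The Krylov--Bogolyubov theorem for skew products with compact fibers \cite[Chapter 1]{Arnold} gives probability measures $\nu_\omega$ on the lines of $\cC(\omega)$ with $A_0\nu_\omega=\nu_{\theta\omega}$.

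Let $\nu^+_\omega$ be the image of $\nu_\omega$ in the projective space of $(\cC\oplus\cS)/\cS$. We first show that $\nu^+_\omega$ is a function of $\omega_{\ge0}$. The quotient space depends only on $\omega_{\ge0}$. In measurable orthonormal frames for the quotient norm, $A_0$ therefore induces a bounded $GL_r(\R)$-valued cocycle over the one-sided shift, with bounded inverse. All its exponents are zero. Indeed, for nonzero $z,z_1\in\cC$, the quotient norm of $T_{0,n}z$ lies between $|\Omega(z,z_1)|/|T_{0,n}z_1|$ and $|T_{0,n}z|$, and we can choose $z_1$ with $\Omega(z,z_1)\neq0$.

The measures $\bar\nu_\omega=\E[\nu^+_\omega\mid\omega_{\ge0}]$ disintegrate an invariant measure of this one-sided skew product. The invariance principle gives $A_0\bar\nu_\omega=\bar\nu_{\theta\omega}$. Hence, for every $n\ge0$,
\[
\E[\nu^+_\omega\mid\omega_{\ge-n}]=T_{-n,0}\,\bar\nu_{\theta^{-n}\omega}=\bar\nu_\omega.
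\]
By martingale convergence, $\nu_\omega^+=\bar\nu_\omega$, as claimed. The same argument for the inverse cocycle shows that the image $\nu^-_\omega$ of $\nu_\omega$ modulo $\cU$ is a function of $\omega_{<0}$.

Now resample $v_{0,i}$. The sequences $\omega$ and $\omega'$ agree off layer $0$. So they have the same spaces $\cU$ and $\cU\oplus\cC$ at time $0$, and the same spaces $\cS$ and $\cC\oplus\cS$ at time $1$. Almost surely, they also satisfy
\begin{equation}\label{same}
\nu^-_{\omega'}=\nu^-_\omega,\qquad\nu^+_{\theta\omega'}=\nu^+_{\theta\omega}.
\end{equation}
For $z\in\cC(\omega)$, let $z'$ be the unique vector of $\cC(\omega')$ with $z'-z\in\cU$. By \eqref{shear}, the vector $z'+t\pi(z')f$ lies in $\cC(\omega)\oplus\cS(\omega)$. Let $\Gamma z$ be its component in $\cC(\omega)$. The first identity in \eqref{same} says that $z\mapsto z'$ takes $\nu_\omega$ to $\nu_{\omega'}$. The second then says that $\Gamma\nu_\omega=\nu_\omega$.

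To compute $\Gamma$, write $f=f_\cU+f_\cC+f_\cS$ according to the splitting \eqref{osel} for $\omega$. Comparing components gives
\[
z'-z=-t\pi(z')f_\cU,\qquad\Gamma z=z+t\pi(z')f_\cC.
\]
The first equation implies $\pi(z)=(1+t\pi(f_\cU))\pi(z')$. Suppose that $t\ne0$ and that $\pi$ does not vanish on $\cC$. Then $1+t\pi(f_\cU)\ne0$, so $\Gamma z=z+\kappa\pi(z)f_\cC$ with $\kappa\ne0$. On $\cC$ we have $\pi=\Omega(\cdot,f_\cC)$, so $f_\cC\ne0$ and $\pi(f_\cC)=0$. Consequently,
\[
\Gamma^kz=z+k\kappa\pi(z)f_\cC.
\]
Under iteration of $\Gamma$, every line outside $\ker\pi$ thus converges to a line in $\ker\pi$. By Poincar\'e recurrence, $\nu_\omega$ is carried by $\ker\pi$. This conclusion is trivial if $\pi$ vanishes on $\cC$.

So $\nu_\omega$ is carried by $\ker\pi$ whenever $t\ne0$. This is a property of $\omega$ alone, and by \eqref{move} it holds almost surely. As $i$ was arbitrary, $\nu_\omega$ is carried by solutions with $\psi_0=0$. By invariance, these solutions also have $\psi_1=0$. They therefore vanish identically, which is a contradiction.\qed

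\subsection*{Proof of Lemma \ref{trans}}
Let $r=\dim(F_0\cap\cS(\omega))$, and let $r'$ be its value after $v_{n,i}$ is resampled. Fix $\varepsilon>0$. Being a measurable function of $(F_0,\omega_{\ge0})$, the variable $r$ agrees with a function of $(F_0,\omega_0,\dots,\omega_k)$ outside an event of probability $\varepsilon$, for some $k$. Resampling preserves the law, so
\begin{equation}\label{stable}
\p(r'\ne r)\le2\varepsilon\qquad\text{for all }n>k\text{ and all }i.
\end{equation}

Suppose that some solution $\Psi$ for $\omega$ has $\Psi_0\in F_0\cap\cS(\omega)$ and $\psi_n(i)\ne0$, and that $t\ne0$. Let $\Psi'$ be any solution for $\omega'$ with $\Psi'_0\in F_0\cap\cS(\omega')$. Since $F_0$ is Lagrangian, $\Omega(\Psi_n,\Psi'_n)=0$. By \eqref{shear},
\[
\Omega(\Psi_j,\Psi'_j)=t\,\psi_n(i)\,\psi'_n(i)\qquad\text{for all }j>n.
\]
Both solutions decay, so $\psi'_n(i)=0$. Then $\Psi'$ is also a solution for $\omega$, and it differs from $\Psi$. So $F_0\cap\cS(\omega')$ is a proper subspace of $F_0\cap\cS(\omega)$, and $r'<r$.

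If $r\ge1$, such a solution $\Psi$ exists for at least one of the $2W$ sites in layers $k+1$ and $k+2$. By \eqref{move} and \eqref{stable}, $\delta\,\p(r\ge1)\le4W\varepsilon$. Since $\varepsilon$ was arbitrary, $r=0$ almost surely.\qed

\section{Proof of Lemma \ref{regular}}\label{app:B}
We may assume that $a\ell\ge1$. Write $k=k(\ell)$, and note that $\gamma k\ge4a\ell-1$ and $\gamma>2a$. Fix a Lagrangian subspace $F$, and let $G=T_{x-\ell,x}F$. This Lagrangian subspace does not depend on the layers in $[x,x+k)$. By Theorem \ref{LDT},
\[
s(T_{x-\ell,x},F)>e^{\gamma\ell}\qquad\text{and}\qquad s(T_{x,x+k},G)>e^{\gamma k},
\]
except with probability $5e^{-\gamma\ell}+5e^{-\gamma k}\le10e^{-a\ell}$. Assume both inequalities, and let $|u|=1$.

If $|T_{x,x-\ell}u|>e^{\gamma\ell/2}$, there is nothing to prove. Otherwise, every unit vector $g\in G$ satisfies
\[
|\Omega(u,g)|=|\Omega(T_{x,x-\ell}u,T_{x,x-\ell}g)|\le e^{\gamma\ell/2}e^{-\gamma\ell}.
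\]
As $G$ is Lagrangian, the maximum of the left side over $g$ is the distance from $u$ to $G$. So $u=g_0+h$, where $g_0\in G$, $|g_0|\ge1/2$ and $|h|\le e^{-\gamma\ell/2}\le\Lambda^{-k}$. Therefore
\[
|T_{x,x+k}u|\ge\tfrac12e^{\gamma k}-1\ge\tfrac12e^{4a\ell-1}-1>e^{a\ell}.
\]
This proves the lemma.\qed

\section{Proof of Lemma \ref{depth}}\label{app:C}
Let $u^\perp$ be a unit vector orthogonal to $u$, and put $h_x=\log(|T_{0,x}u^\perp|/|T_{0,x}u|)$. Then $h_0=0$, and $|h_{x+1}-h_x|\le4$ because $\|A_x\|\le5$. Also $\log(\|T_{0,x}\|/|T_{0,x}u|)\le1+\max(h_x,0)$. It therefore suffices to bound $\E\max_{x\le n-3}h_x$.

Let $\Phi$ be the solution with $\Phi_n=(1,0)$, and let $d$ denote the sine of the angle between two lines. Since $\Omega$ is conserved, for every $x$ we have
\[
Y:=\log\frac{|\Omega(u^\perp,\Phi_0)|}{|\Omega(u,\Phi_0)|}=h_x+\log\frac{d(T_{0,x}u^\perp,\Phi_x)}{d(T_{0,x}u,\Phi_x)}\in[-\infty,\infty].
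\]
Let $\eta=c\lambda^3$ be as in Lemma \ref{three} below, and set $\Delta=2\log(1/\eta)+5$. For $j\ge1$, let $\chi_j$ be the first $x$ with $h_x\ge j\Delta$.

Fix $x\le n-3$, and condition on all sites except $x,x+1,x+2$. This determines the event $\{\chi_j=x\}$, the matrix $T_{0,x}$ and the vector $\Phi_{x+3}$. By Lemma \ref{three}, with conditional probability at least $4^{-3}$, both distances in the formula for $Y$ lie in $[\eta,1]$. On $\{\chi_j=x\}$, this puts $Y$ in the interval
\[
I_j=\big[\,j\Delta-\log(1/\eta),\ j\Delta+4+\log(1/\eta)\,\big].
\]
Summing over $x$ gives $\p(\chi_j\le n-3)\le64\,\p(Y\in I_j)$. The intervals $I_j$ are disjoint, so $\sum_j\p(\chi_j\le n-3)\le64$. Hence $\E\max_{x\le n-3}h_x\le65\Delta$.\qed

\section{Proof of Lemma \ref{transparent}}\label{app:D}
At energy zero, the one-step matrix is $A(v)=\left(\begin{smallmatrix}-v&-1\\1&0\end{smallmatrix}\right)$. Let $R=A(0)$, a rotation by a right angle. For a word $w=(v_1,\dots,v_k)$, let $T(w)=A(v_k)\cdots A(v_1)$, and let $N(w)$ be the largest norm of $T$ over the prefixes of $w$. Put $w^*=(-v_k,\dots,-v_1)$. Since $A(-v)=-A(v)^\top$,
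\begin{equation}\label{mirror}
T(w^*)=(-1)^kT(w)^\top=(-1)^kR\,T(w)^{-1}R^{-1}.
\end{equation}
The idea is to follow a word by the mirror image of an independent word, and to favor cancellation between the two very slightly at every dyadic scale.

For $2\le j\le J$, define
\[
\cB_j=\big\{w\in\{-\lambda,\lambda\}^{2^j-1}:\ \|T(w)+R\|\le6\lambda,\ N(w)\le1+j/J\big\},
\]
and let $d_j$ be the Hamming distance to $\cB_j$. Set $t=\lceil5J\log J\rceil$, and note that $\lambda tJ\to0$ as $\lambda\to0$.

Suppose that $w$ differs from some $\tilde w\in\cB_j$ in at most $t$ letters. For corresponding prefixes $p$ and $\tilde p$, the matrix $T(\tilde p)^{-1}T(p)$ is a product of at most $t$ factors. Each is within $8\lambda$ of the identity, because $N(\tilde w)\le2$. Hence
\begin{equation}\label{near}
d_j(w)\le t\quad\Longrightarrow\quad\|T(w)+R\|\le C\lambda t,\qquad N(w)\le1+j/J+C\lambda t.
\end{equation}

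We construct laws $\mu_j$ on words of length $2^j-1$ with $\mu_j(d_j\le t)\ge1/2$. Since $R^3=-R$, every word of length three lies in $\cB_2$, and we take $\mu_2$ uniform. Given $\mu_j$, let $w,w'$ be independent samples from it, and let $v=\pm\lambda$ be an independent fair letter. Let $\tilde\mu$ be the law of the concatenation $z=(w,v,(w')^*)$.

The ball of radius $C\lambda t$ about $-R$ can be split into $Ct^4$ cells of diameter at most $\lambda$. By \eqref{near} and the Cauchy--Schwarz inequality, with probability at least $ct^{-4}$ we have
\begin{equation}\label{match}
d_j(w)\le t,\qquad d_j(w')\le t,\qquad\|T(w)-T(w')\|\le\lambda.
\end{equation}
We check that \eqref{match} implies $z\in\cB_{j+1}$. By \eqref{mirror},
\[
T(z)+R=-R\,T(w')^{-1}\big(R^{-1}A(v)T(w)-T(w')\big).
\]
Here $\|T(w)\|,\|T(w')\|\le2$, and $R^{-1}A(v)$ is within $\lambda$ of the identity. So $\|T(z)+R\|\le6\lambda$.

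A prefix of $z$ is either a prefix of $w$, or is obtained from $z$ by removing a suffix $p^*$, where $p$ is a prefix of $w'$. In the second case its matrix is $T(p^*)^{-1}T(z)$, whose norm is at most $N(w')(1+6\lambda)$ by \eqref{mirror}. Since $\lambda tJ$ is small, \eqref{near} gives $N(z)\le1+(j+1)/J$. This proves that $\tilde\mu(\cB_{j+1})\ge ct^{-4}$.

Now let $\mu_{j+1}$ be proportional to $e^{-d_{j+1}/J}\tilde\mu$. Its normalizing constant is at least $ct^{-4}$. So, for small $\lambda$,
\[
\mu_{j+1}(d_{j+1}>t)\le Ct^4e^{-t/J}\le Ct^4J^{-5}\le1/2.
\]
This completes the induction.

When one letter is changed, each of the $J-2$ tilts changes $\log\mu_J$ by at most $1/J$. Hence the one-site conditional probabilities of $\mu_J$ lie in $[\frac1{1+e},\frac e{1+e}]\subset[\frac14,\frac34]$. Finally, \eqref{near} gives $\mu_J(N\le3)\ge1/2$.\qed

\section{Additional Technical Lemmas}\label{app:E}
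In this appendix, $W=1$, $B_n=1$, $|E|\le3$ and $0<\lambda\le1/2$.

\begin{lem}\label{three}
There is an absolute constant $c\in(0,1)$ with the following property. For any nonzero $\Phi_3$ and any two lines, there are $V_0,V_1,V_2\in\{-\lambda,\lambda\}$ such that $\Phi_0=T_{3,0}\Phi_3$ is at $d$-distance at least $\eta=c\lambda^3$ from both lines.
\end{lem}

\begin{proof}
Since $d$ is a metric, it suffices to reach three lines at mutual distance at least $2\eta$. In the coordinate $\zeta_x=\psi_{x-1}/\psi_x\in\R\cup\{\infty\}$,
\[
\zeta_x=E-V_x-\frac1{\zeta_{x+1}},\qquad d(\zeta,\zeta')=\frac{|\zeta-\zeta'|}{\sqrt{(1+\zeta^2)(1+\zeta'^2)}}.
\]
The map $\zeta\mapsto-1/\zeta$ is an isometry, and translations by at most $4$ are uniformly bi-Lipschitz. If $|\zeta_{x+1}|\ge1/5$, the two possible values of $\zeta_x$ are at distance at least $c\lambda$. If $|\zeta_{x+1}|<1/5$, then $|\zeta_x|\ge1/5$. So in two steps we can always reach two points at distance at least $c\lambda$.

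Let $p,q$ be their images under $\zeta\mapsto-1/\zeta$, with $|p|\le|q|$. Then $|p|\le C/\lambda$, because $d(p,q)\le2d(p,\infty)$. In the third step, the two points $E+p\pm\lambda$ are at distance at least $c\lambda^3$ from each other. Of the points $E+q\pm\lambda$, take the one farther from $E+p$ on the real line. Its distance from both points $E+p\pm\lambda$ is at least $c\,d(p,q)\ge c'\lambda$.
\end{proof}

\begin{lem}\label{word}
For every $j\ge1$, some word in $\{-\lambda,\lambda\}^{2j}$ has a transfer matrix $T$ with $\|T\|^2\ge\frac13(1+\lambda^2/3)^j$.
\end{lem}

\begin{proof}
Start from $\Psi_0=(1,0)$, and let $q_x=\psi_x^2-E\psi_x\psi_{x-1}+\psi_{x-1}^2$. Then $q_0=1$ and $q_x\le3|\Psi_x|^2$. A direct computation gives
\[
q_{x+1}=q_x+V_x^2\psi_x^2-V_x\psi_x(E\psi_x-2\psi_{x-1}).
\]
Choose the sign of each $V_x$ so that $q_{x+1}\ge q_x+\lambda^2\psi_x^2$. Then
\[
q_{x+2}\ge q_x+\lambda^2|\Psi_{x+1}|^2\ge q_x+\lambda^2q_{x+1}/3\ge(1+\lambda^2/3)q_x,
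\]
and the lemma follows by iteration.
\end{proof}

\end{document}
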